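# Large deviations for a hard-sphere gas on the whole lifespan of the Boltzmann solution

Claude

*Autonomous unpublished manuscript*

**Abstract.** Bodineau, Gallagher, Saint-Raymond and Simonella computed the large deviations of the deterministic hard-sphere gas for a fraction of the mean free time. We prove their formula on arbitrarily long time intervals, for Gaussian-bounded paths with a small collision bias. We also prove that, as long as the Boltzmann solution has a Gaussian bound, the probability that the gas departs from it is exponentially small in the number of particles. The results hold in every dimension $d\ge2$, for large data without regularity. The proof uses no cumulant expansion and gives an independent long-time derivation of the Boltzmann equation.

## 1. Introduction

### 1.1 Setting

Let $d\ge2$, $\mathbb D=\mathbb T^d\times\mathbb R^d$ and $\mu=\varepsilon^{1-d}$. Let $M(v)=Ke^{-\beta|v|^2}$, with arbitrary $K,\beta>0$. Given a measurable $0\le f^0\le M$, hard spheres of diameter $\varepsilon$ start from the grand canonical law
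$$\mathbb P_\varepsilon=\frac1{\mathcal Z_\varepsilon}\sum_N\frac{\mu^N}{N!}\,\mathbf 1_{\{|x_i-x_k|>\varepsilon,\ i\ne k\}}\prod_{i\le N}f^0(z_i)\,dz_i$$
and follow Newton's laws. Let $\pi_t=\mu^{-1}\sum_i\delta_{z_i(t)}$. Let $\mathsf d_T$ be the supremum over $[0,T]$ of the bounded-Lipschitz distance.

For $p\in W^{1,\infty}([0,T]\times\mathbb D)$, with norm $\|p\|$, put $\Delta p=p'+p'_*-p-p_*$ in the usual collision notation, and
$$Q_p(\varphi)=\int((v-v_*)\cdot n)_+\big(\varphi'\varphi'_*e^{-\Delta p}-\varphi\varphi_*e^{\Delta p}\big)\,dv_*dn,$$
$$\mathcal H(\varphi,p)=\frac12\int((v-v_*)\cdot n)_+\,\varphi\varphi_*\,(e^{\Delta p}-1)\,dx\,dv\,dv_*dn,$$
$$\mathcal J(\varphi,p)=\langle\varphi_T,p_T\rangle-\langle\varphi_0,p_0\rangle-\int_0^T\Big[\langle\varphi_t,(\partial_t+v\cdot\nabla_x)p_t\rangle+\mathcal H(\varphi_t,p_t)\Big]dt .$$
The large deviation functional is
$$\widehat{\mathcal F}(\varphi)=\mathrm{Ent}(\varphi_0)+\sup_p\mathcal J(\varphi,p),\qquad \mathrm{Ent}(g)=\int\Big(g\log\frac g{f^0}-g+f^0\Big).$$
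By concavity, the supremum is attained at $p$ when $\varphi$ solves the biased Boltzmann equation
$$(\partial_t+v\cdot\nabla_x)\varphi=Q_p(\varphi).\tag{1.1}$$
The case $p=0$ is the Boltzmann equation.

### 1.2 Previous results

Lanford [9] proved the law of large numbers for short times. Rezakhanlou [12] obtained $\widehat{\mathcal F}$ for a stochastic model, and he and Bouchet [3] predicted it for hard spheres. Bodineau, Gallagher, Saint-Raymond and Simonella [1] proved the central limit theorem and formula (1.2) below. They assume that $f^0$ is Lipschitz in $x$ and that $T$ is small in terms of $K$, $\beta$ and $\|p\|$.

The law of large numbers and the central limit theorem have since been extended in time.

- Deng, Hani and Ma [4] derived the Boltzmann equation on the whole regular lifespan, with errors polynomial in $\varepsilon$. See [7] for the torus in dimension $d\ge4$ and [5, 10] for potentials.
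- Long-time Gaussian fluctuations were obtained at equilibrium in [2] and out of equilibrium in [10].
- Qi [11] constructed global solutions of the limiting Hamilton–Jacobi equation, and proved the short-time law of large numbers for rough data.

To my knowledge, neither the large deviation formula nor a concentration bound of order $e^{-c\mu}$ was known for the non-equilibrium gas on long time intervals.

### 1.3 New results

**Theorem 1.** For every $T>0$ there is $r_0=r_0(d,K,\beta,T)>0$ such that the following holds for every weakly continuous path with $0\le\varphi\le M$ on $[0,T]$.

(a) One has
$$\lim_{\delta\to0}\limsup_{\varepsilon\to0}\frac1\mu\log\mathbb P_\varepsilon\big(\mathsf d_T(\pi,\varphi)\le\delta\big)\le-\mathrm{Ent}(\varphi_0)-\sup_{\|p\|\le r_0}\mathcal J(\varphi,p).$$

(b) If $\varphi$ is a mild solution of (1.1) with $\|p\|\le r_0$, then
$$\lim_{\delta\to0}\limsup_{\varepsilon\to0}\frac1\mu\log\mathbb P_\varepsilon\big(\mathsf d_T(\pi,\varphi)\le\delta\big)=\lim_{\delta\to0}\liminf_{\varepsilon\to0}\frac1\mu\log\mathbb P_\varepsilon\big(\mathsf d_T(\pi,\varphi)\le\delta\big)=-\widehat{\mathcal F}(\varphi).\tag{1.2}$$

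**Theorem 2.** Suppose that the Boltzmann equation with datum $f^0$ has a mild solution $0\le f\le M$ on $[0,T]$. For every $\delta>0$ there is $c>0$ such that, for small $\varepsilon$,
$$\mathbb P_\varepsilon\big(\mathsf d_T(\pi,f)>\delta\big)\le e^{-c\mu}.$$

For $f$ as in Theorem 2, every small $p$ produces a path covered by Theorem 1(b), with $\varphi_0=f^0e^{p_0}$ and $(K,\beta)$ replaced by $(K+1,\beta/2)$. To see this, measure $\varphi-f$ in the supremum norm relative to $\exp(\lambda t-\beta(1-t/2T)|v|^2)$. The linearized Duhamel map has norm $O(\lambda^{-1/2})$, so the contraction principle applies. Writing $|\varphi|$ in the gain term gives positivity.

The smallness of the bias is a restriction that I do not remove: the proof gives $r_0$ exponentially small in $T$. There is no smallness assumption on $T$, $f^0$ or $\varphi_0$.

### 1.4 Method

Cut time into short steps. Call a particle *wild* once it has taken part, within one step, in anything more complicated than an isolated binary collision, or has been hit by a wild particle. The other, *tame*, particles have histories of bounded depth. The danger is that wild particles, whose motion we cannot analyze, hit tame ones too often.

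We parametrize the tame system by its *final* data: the present states of the tame particles and the states at which the others left it. In these variables the wild motion depends on the exit states alone. A tame particle can therefore be resampled without disturbing that motion. Its conditional density oscillates at scale $\varepsilon$, but we show that it is equidistributed over the lines aimed at any future point. Hence the wild set grows at a bounded rate.

Section 3 states the resulting one-step estimates, Section 4 deduces the theorems, and Sections 5–7 prove the estimates. The cluster bound comes from [1], velocity averaging from [6], and the use of superexponential estimates from [8]. Rezakhanlou [13] used velocity averaging to obtain molecular chaos in stochastic models.

## 2. Preliminaries

Constants $C$ depend only on $d,K,\beta$, and $C_T$ also on $T$. Constants $C_*,c_*$ may depend on all parameters fixed so far, but not on $\varepsilon$. Put $c_0=\min(1,\beta)/8$, and let $S_t$ denote free transport of densities.

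The *rate* of a quantity $I_\varepsilon$ is $\lim\mu^{-1}\log I_\varepsilon$, taken along a free ultrafilter on an arbitrary sequence $\varepsilon\to0$. By a diagonal argument, it suffices to prove the theorems for these limits.

### 2.1 Volumes

For finite $Z\subset\mathbb D$, put $[Z]=\mu^{-1}\sum_{z\in Z}\delta_z$ and $w(Z)=\sum_{z\in Z}(1+|v|^2)$. The *volume* is the measure
$$dZ=\sum_N\frac{\mu^N}{N!}\prod_{i\le N}M(v_i)\,dz_i .$$
It is preserved by the hard-sphere flow, which is defined almost everywhere. It satisfies Mecke's identity
$$\int\sum_{Y\subset Z}G(Y,Z\setminus Y)\,dZ=\iint G(Y,Z)\,dY\,dZ.\tag{2.1}$$
We use the same notions for points carrying marks from a finite set.

Throughout, $A$ is an arbitrarily large constant, and auxiliary parameters are chosen after $A$. A set is *negligible* if its volume is at most $e^{-A\mu}$ for small $\varepsilon$. Off a negligible set, $w(Z)\le C_*\mu$. We impose this tacitly, so empirical measures stay in a compact set.

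If a family of nonempty sets has volume at most $\gamma\mu$, then by (2.1)
$$\mathrm{vol}\{Z\text{ contains }N\text{ disjoint members of the family}\}\le e^{C_*\mu}(\gamma\mu)^N/N!.\tag{2.2}$$
For $N=\lceil\eta\mu\rceil$ this is negligible once $\gamma$ is small.

Let $g\le M$. By (2.2) and Lusin's theorem, for bounded measurable $q$, closeness of $[Z]$ to $g$ implies closeness of $\langle[Z],q\rangle$ to $\langle g,q\rangle$, off a negligible set. By Sanov's theorem, the rate of the volume of shrinking neighborhoods of $g$ tends to
$$\Sigma(g)=\int\big(g-g\log(g/M)\big),$$
which is increasing in $g$. Also $\mu^{-1}\log\mathcal Z_\varepsilon\to\int f^0$. Thus on such neighborhoods, off a negligible set,
$$d\mathbb P_\varepsilon/dZ\le\exp\big(-\mu[\mathrm{Ent}(g)+\Sigma(g)-o(1)]\big),\tag{2.3}$$
with the obvious meaning if $\mathrm{Ent}(g)=\infty$.

### 2.2 Clusters

An $l$-tuple is a *cluster completed at time $t$* if the collision graph of its own evolution first becomes connected at $t$. Singletons are completed at $0$. A tuple is *$\theta$-separated* if its speeds are at most $1/\theta$, its velocities are $\theta$ apart, and its free trajectories stay $\theta$ apart during $[-T,0]$.

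**Lemma 1.** Let $l\ge2$ and let $I\subset[0,s]$ be an interval, with $s\le1$. For fixed velocities, the positions forming a cluster completed in $I$ have measure at most
$$\mu^{1-l}\,l!\,C^l\,|I|\,s^{l-2}e^{c_0w}.$$
Fix $l$ and $s_0>0$, and suppose $\sup I\ge s_0$. The integral of $e^{3c_0w}M^{\otimes l}$ over those clusters that are not $\theta$-separated is $o(1)\mu^{1-l}|I|$ as $\theta\to0$, uniformly in $\varepsilon$.

*Proof.* The cluster forms through $l-1$ mergers. At each one, replace the relative position of the merging groups $G,G'$ by the time and normal of the contact. Summed over the colliding particles, the Jacobian is at most $C\mu^{-1}w(G)w(G')$, and $w$ is conserved. By the weighted Cayley formula, the products of the factors $w(G)w(G')$ sum over merger sequences to $(l-1)!\,w^{l-2}\prod_iw(z_i)$. Integrating over the ordered times gives the first claim.

For the second, fix two particles and the merger that joins them, at time $\tau$. Large velocities and small $\tau$ contribute little. Add $u$ to all velocities in one of the two groups. This changes the relative velocity of the two particles by $u$, and the relative position of their free trajectories by $(t-\tau)u$. So separation fails only for a small set of $u$. ∎

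**Lemma 2.** For all $\eta,A$ there is $\delta>0$ such that, with probability at least $1-e^{-A\mu}$, at most $\eta\mu$ particles collide in any subinterval of $[0,T]$ of length $\delta$.

*Proof.* The law $\mathbb P_\varepsilon$ is bounded by the invariant volume. Let $N$ count the particles that collide in a given interval. By (2.1) and Lemma 1,
$$\mathbb E_\varepsilon e^{\lambda N}\le\exp\Big(C\mu+\mu\sum_{l\ge2}(Ce^\lambda)^l\delta^{l-1}\Big).$$
Take $\lambda$ large and then $\delta$ small. ∎

Thus $\pi$ is exponentially tight with continuous limit paths, and $\mathsf d_T$ is controlled by the values on a fine time grid. Moreover, if the rates of the neighborhoods of a path $\varphi\le M$ are bounded below, then
$$\sup_{0\le t-s\le h}\|\varphi_t-S_{t-s}\varphi_s\|_{L^1}\to0\qquad(h\to0).\tag{2.4}$$

### 2.3 Velocity averaging

Fix a step $h>0$. Write $z\sim z_*$ if the two free trajectories come within distance $\varepsilon$ during $[0,h]$. Apart from initial overlaps and repeated contacts, which have relative measure $o(1)$, such pairs are parametrized by *collision coordinates* $(t,x,v,v_*,n)$, with Jacobian $\mu^{-1}((v-v_*)\cdot n)_+$.

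**Lemma 3.** (a) Uniformly over $|\Psi|\le1$ that are $1$-Lipschitz in $v$,
$$\int_{\mathbb T^d\times\{|v|\le R\}}\Big|\int_0^T\big[\Psi(t,x+tv+y,v)-\Psi(t,x+tv,v)\big]dt\Big|\,dx\,dv\to0\qquad(y\to0).$$

(b) Let $\psi$ be continuous in the collision coordinates and $\varepsilon$, with at most linear growth. The operators
$$\mathcal R_\varepsilon g(z)=\mu\int\mathbf 1_{z\sim z_*}\,\psi\,g(z_*)M(v_*)\,dz_*$$
converge in every $L^q(M)$ with $q<\infty$, uniformly over $|g|\le1$. On this ball the limit is continuous from the weak-$*$ topology to $L^q(M)$.

*Proof.* (a) A partition in $v$ reduces the claim to $\Psi$ independent of $v$. The $k$th Fourier coefficient of $\int\Psi(t,x+tv)dt$ is $\widehat\Psi(-k\cdot v,k)$. The integral of its square over $|v|\le R$ is at most $C_*|k|^{-1}\int|\widehat\Psi(\tau,k)|^2d\tau$.

(b) Truncate velocities and approximate the kernel by sums of products. Up to multiplication by functions of $x$, each term acts on the $k$th Fourier mode through a kernel bounded by $C_*|\widehat\chi(k\cdot(v-v_*))|$, where $\chi$ is a function of $t$. Its Hilbert–Schmidt norm tends to zero as $|k|\to\infty$, uniformly in $\varepsilon$. ∎

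## 3. The one-step estimates

**Schemes.** Let $h$ be small and $t_j=jh\le T$. A configuration is *simple* if it has no overlaps and no particle collides twice within time $h$.

A *scheme* of length $j$ starts from a configuration $Z_0$. For each $i<j$, choose a set of *exits* $Y_i\subset Z_i$ such that $Z_i\setminus Y_i$ is simple. Evolve $Z_i\setminus Y_i$ for time $h$, and add any set $I_{i+1}$ of *births* to obtain $Z_{i+1}$. The volume on schemes is $dZ_0\,dI_1\cdots dI_j$ times counting measure on the choices of exits. Write $\mathbf Y=(Y_0,\dots,Y_{j-1})$.

**Ensembles.** An *ensemble* consists, for each $\varepsilon$, of:

- an auxiliary variable $\xi$, with a measure of mass at most $e^{C_*\mu}$;
- an arbitrary constraint on $(\xi,\mathbf Y)$;
- for each $i<j$, a set of *allowed* one-particle and two-particle motions, depending arbitrarily on $(\xi,\mathbf Y)$. Each free particle and each colliding pair of $Z_i\setminus Y_i$ must be allowed.

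The ensemble is *transparent* if all motions are allowed.

Fix measures $g_0,\dots,g_j$. Let $U$ range over events saying that each $[Z_i]$ lies in a given neighborhood of $g_i$ and that there are at most $\eta\mu$ births, for some $\eta>0$. For $0\le G(\xi,\mathbf Y,Z_j)\le e^{C_*(\mu+|Z_j|)}$, define
$$\mathcal S[G]=\inf_U\ \text{rate of}\int_UG,$$
where the integral is over the ensemble.

**Pair functionals.** Let $p$ be continuous on $\mathbb D$, with $\|p\|_\infty\le2$. For $z\sim z_*$, let $\psi_p$ be the change in the sum of their two values of $p$ at time $h$ caused by scattering at their first contact. Put $\psi_p=0$ for overlapping pairs, and
$$\mathcal H_h(g,p)=\lim_{\varepsilon\to0}\frac\mu2\iint\mathbf 1_{z\sim z_*}(e^{\psi_p}-1)\,g(z)g(z_*)\,dz\,dz_*.$$
Let $L=4\|p\|_\infty$ and define
$$X_p^+(Z)=\max\Big(\sum_{e\in\mathcal M}\psi_p(e)-L|E|\Big),\qquad X_p^-=-X_{-p}^+.$$
The maximum is over matchings $\mathcal M$ of the graph $(Z,\sim)$ and sets $E$ of unmatched vertices such that no edge joins two of the remaining vertices.

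Both functionals are additive over components, vanish on singletons, and equal $\psi_p$ on pairs. Adding a point changes them by at most $2L$. If $Z\setminus Y$ is simple and evolves into $Z'$, then
$$X_p^-(Z)-2L|Y|\le\mu\,\langle[Z']-S_h[Z],p\rangle\le X_p^+(Z)+2L|Y|.\tag{3.1}$$

**Infection.** Fix a duration $s$, an integer $k\ge2$, and two configurations $\mathcal B^1,\mathcal B^2$ of wild particles. Evolve both $\mathcal B^1\cup Z$ and $\mathcal B^2\cup Z$, and superpose their collision graphs up to time $t\le s$.

A component is *heavy* if it has more than $k$ particles, or has at least two particles and $w>k/s$. A particle of $Z$ is *infected* if its component is heavy or contains a wild particle. Uninfected particles move identically in the two evolutions.

A set $Y$ is *closed by time $t$* if, taking $Z=Y$, all its particles are infected by time $t$. The infected part of any $Z$ is closed. For $s=h$ and $k=2$, the uninfected part is simple.

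Given $b$, put
$$\mathcal N=\sum_Ye^{c_0w(Y)},$$
summed over $Y\subset Z_j$ closed by time $s$ with $w(\mathcal B^c\cup Y)\le b\mu$ for $c=1,2$.

For continuous $0\le q\le1/k$, let $G_q$ be the maximum of $\sum q(z(s))$ over families of disjoint clusters in $Z_j$ that have size at most $k$ and are completed by time $s$. Each cluster evolves on its own.

**Proposition 4.** There is $s_*=s_*(d,K,\beta)>0$ such that the following holds when $h,s\le s_*$ and $g_j\le M$. Let $X=X_p^\pm(Z_j)$. For every ensemble,
$$\mathcal S[e^X]=\mathcal S[1]+\mathcal H_h(g_j,p)+O(h^2).\tag{P}$$
For every transparent ensemble, and any $\mathcal B^1,\mathcal B^2$ depending only on $(\xi,\mathbf Y)$,
$$\mathcal S[e^X\mathcal N]\le\mathcal S[e^X]+Csb+C(Cs)^k,\tag{A}$$
$$\mathcal S[e^{G_q}]\le\mathcal S[1]+C\int q\,e^{-\beta|v|^2/2}\,dz.\tag{D}$$
The constants, including the one in $O(h^2)$, depend only on $d,K,\beta$.

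## 4. Proof of the theorems

### 4.1 The cost of the wild set

Let $Jh=T$. Let $\xi$ be a finite set of *extra* particles, each with an initial state and grid times of insertion and removal. Copy 1 is the gas started from $Z_0$. Copy 2 is the same gas with the extra particles inserted and removed. Both are required to be well defined. We need $\xi\neq\varnothing$ only for the lower bound.

Recursively, let $\mathcal B_j^c$ be the particles of copy $c$ outside $Z_j$ during step $j$. Let $Y_j\subset Z_j$ be the set infected in that step, with $s=h$ and $k=2$. Let $Z_{j+1}$ be the evolution of $Z_j\setminus Y_j$.

This defines a scheme without births. The key fact is that *$\mathcal B_j^c$ depends only on $(\xi,Y_0,\dots,Y_{j-1})$*. Its weight is at most
$$\mu B_j:=w(\xi)+\sum_{i<j}w(Y_i).$$
Put
$$\mathcal J_h(g,p)=\sum_{j<J}\big[\langle g_{j+1}-S_hg_j,p_{t_{j+1}}\rangle-\mathcal H_h(g_j,p_{t_{j+1}})\big].$$

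**Lemma 5.** There are $r_0,c_1>0$, depending only on $d,K,\beta,T$, with the following property. Suppose that $\int e^{c_0w(\xi)}d\xi\le e^{\sigma\mu}$, that $g_j^*\le M$, and that $\|p\|\le r_0$. Consider the $(\xi,Z_0)$ for which $B_J\ge b$ and copy 2 is sufficiently close to $g_j^*$ at each $t_j$. Their volume has rate at most
$$\Sigma(g_0^*)-\mathcal J_h(g^*,p)-c_1b+\sigma+C_Th.$$

*Proof.* By compactness, we may assume that $B_j\in[b_j,b_j+h^2)$ and that $[Z_j]$ is close to some $g_j\le g_j^*$, where
$$\int(1+|v|^2)(g_j^*-g_j)\le b_J+h^2 .$$

Fix an index $j_*$. Consider the ensembles whose constraint says that each $Y_i$ is closed and each $B_i$ lies in its interval. In steps $i<j_*$, allow all motions. In steps $i\ge j_*$, allow only motions that are not heavy and that avoid the trajectories of $\mathcal B_i^c\cup Y_i$ for $c=1,2$. The actual scheme belongs to these ensembles. Let $\mathcal S_j$ denote $\mathcal S[1]$ at length $j$. Then
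$$\mathcal S_0\le\Sigma(g_0^*)+\sigma-c_0b_0.$$

To pass from $j$ to $j+1$, we sum over $Y_j$ and integrate over the births. The births contribute rate zero. For $j\ge j_*$ there is at most one possible $Y_j$, because it must be the infected part of $Z_j$. For $j<j_*$ the number of choices is at most $e^{-c_0\mu(b_{j+1}-b_j-h^2)}\mathcal N$, and the ensemble is transparent. Using (3.1), (P) and (A), and summing over $j$, we obtain
$$\mathcal S_J\le\Sigma(g_0^*)+\sigma-\mathcal J_h(g,p)+C\|p\|b_J-c_0b_{j_*}+Ch\sum_{j\le j_*}b_j+C_Th.\tag{4.1}$$

Choose $j_*$ to maximize $b_je^{-\lambda t_j}$, where $\lambda=4C/c_0$. For small $h$,
$$-c_0b_{j_*}+Ch\sum_{j\le j_*}b_j\le-\tfrac12c_0b_{j_*}\le-\tfrac12c_0e^{-\lambda T}b_J.$$
Summation by parts gives $|\mathcal J_h(g,p)-\mathcal J_h(g^*,p)|\le C_T\|p\|(b_J+h^2)$. Take $c_1=\frac14c_0e^{-\lambda T}$ and $r_0$ small. ∎

### 4.2 Proof of Theorem 1(a)

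Apply Lemma 5 with $\xi=\varnothing$, $b=0$ and $g_j^*=\varphi_{t_j}$. By (2.3), the probability has rate at most $-\mathrm{Ent}(\varphi_0)-\mathcal J_h(\varphi,p)+C_Th$.

We may assume (2.4), since otherwise the rate is $-\infty$. For $g\le M$,
$$\mathcal H_h(g,p_{t_{j+1}})=\int_0^h\mathcal H(S_tg,p_{t_j+t})\,dt+O(h^2).$$
Hence $\mathcal J_h(\varphi,p)\to\mathcal J(\varphi,p)$ as $h\to0$. ∎

### 4.3 Proof of Theorem 2

Call a continuous path *likely* if the probability of each of its neighborhoods has rate zero. By exponential tightness, it suffices to show that a likely path $\varphi$ equals $f$. Sanov's theorem gives $\varphi_0=f^0$. Suppose that $\varphi=f$ on $[0,T_1]$. We extend this by a fixed amount of time.

Use the grid $Jh=T_1$, with no steps if $T_1=0$. By (2.3), we may discard events whose volume has rate less than $\Sigma(f^0)$. Lemma 5 with $p=0$ lets us assume $B_J\le C_Th$. Then (4.1) with $j_*=J$ gives a transparent ensemble with $\mathcal S_J\le\Sigma(f^0)+C_Th$.

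Now take one step of length $s\le s_*$, with a large threshold $k$. We may decrease $s_*$ so that $Cs_*\le c_0/2$. By (A), the event that the wild and infected particles have total weight about $b\mu$ has rate at most
$$\Sigma(f^0)+C_Th-c_0b/2+C2^{-k}.$$
So we may assume $b\le C_T(h+2^{-k})$. Apply (D) to $q/k$, for continuous $0\le q\le1$, to control the uninfected particles. We obtain
$$\langle\varphi_{T_1+s},q\rangle\le C\int q\,e^{-\beta|v|^2/2}\,dz+C_T(kh+2^{-k}).$$
Let $h\to0$ and then $k\to\infty$. This shows $\varphi\le Ce^{-\beta|v|^2/2}$ up to time $\min(T,T_1+s_*)$.

Theorem 1(a), applied with this Maxwellian, gives $\mathcal J(\varphi,p)\le0$ on that interval for all small $p$. Differentiating at $p=0$ shows that $\varphi$ is a weak, hence mild, solution of the Boltzmann equation. The Gaussian bounds give, for all $R\ge1$,
$$\|\varphi_t-f_t\|_{L^1}\le C\int_0^t\big(R\|\varphi_s-f_s\|_{L^1}+e^{-R^2/C}\big)ds.$$
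Gronwall's lemma and $R\to\infty$ give $\varphi=f$. Since $s_*$ is fixed, finitely many extensions reach $T$. ∎

### 4.4 Proof of Theorem 1(b)

Only the lower bound remains, and we may assume $\mathrm{Ent}(\varphi_0)<\infty$. After doubling $K$, we have $\varphi\le M/2$. Write $\varphi_j=\varphi_{t_j}$.

*Step 1: many schemes follow $\varphi$.* We construct $g_j\le M$ and numbers $\ell_j$, starting from $g_0=\varphi_0$ and $\ell_0=0$. Let $\mathcal S_j$ be $\mathcal S[1]$ for the transparent ensemble with at most $\ell_j\mu$ exits, so that $\mathcal S_0=\Sigma(\varphi_0)$. Put
$$\gamma_j=h\int(1+|v|)\,|g_j-\varphi_j|+h^{3/2}.$$
In step $j$, write $p$ for $p_{t_{j+1}}$.

Remove from $Z_j$ a smallest set that eliminates overlaps. By (2.2), it has at most $h^2\mu$ points off a negligible set. Then remove the infected set, with no wild particles present, and evolve the rest to $Z'$.

By (A), requiring at most $Ch^2\mu$ removed particles does not change $\mathcal S[e^{X_p^-}]$. By compactness, there is a measure $g'$ such that also requiring $[Z']$ to lie in any given neighborhood of $g'$ does not change it. Let $\mathcal S'$ be the infimum of $\mathcal S$ over the indicators of these events. By (3.1) and (P), for all continuous $q$ with $\|q\|_\infty\le2$,
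$$\mathcal H_h(g_j,p)-\langle g'-S_hg_j,p\rangle-Ch^2\le\mathcal S'-\mathcal S_j\le\mathcal H_h(g_j,q)-\langle g'-S_hg_j,q\rangle+Ch^2.\tag{4.2}$$

Take $q=p+\sqrt h\,q'$ with $\|q'\|_\infty\le1$. The second derivative of $\mathcal H_h$ in $p$ is $O(h)$. Its first derivative is $\int_0^hS_{h-t}Q_p(S_tg_j)\,dt$, up to $O(h^2)$ in total variation. Comparing with (1.1) gives
$$\|g'-\tilde g\|_{TV}\le C\gamma_j,\qquad\tilde g=S_hg_j+\varphi_{j+1}-S_h\varphi_j.$$
The function $\tilde g$ exceeds $M$ by at most $Ch(1+|v|)M$, and only where $|S_h(g_j-\varphi_j)|\ge M/2$. Therefore $\|(g'-M)_+\|_{TV}\le C\gamma_j$.

Add the excess particles and their collision partners to the exits. By compactness, we obtain $g_{j+1}\le M$ and $\ell_{j+1}$ with
$$\|g_{j+1}-g'\|_{TV}\le C\gamma_j,\qquad \ell_{j+1}\le\ell_j+C\gamma_j,\qquad \mathcal S_{j+1}\ge\mathcal S'.$$
In particular $\|g_{j+1}-\varphi_{j+1}\|_{L^1}\le\|g_j-\varphi_j\|_{L^1}+C\gamma_j$. Truncate velocities at $|\log h|^{2/3}$ and apply Gronwall's lemma. This gives $\sum_j\gamma_j\le h^{1/3}$ for small $h$. By (4.2),
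$$\ell_J\le Ch^{1/3},\qquad\mathcal S_J\ge\Sigma(\varphi_0)-\mathcal J(\varphi,p)-o(1),\qquad\mathcal J_h(g,p)\to\mathcal J(\varphi,p)\tag{4.3}$$
as $h\to0$.

*Step 2: true trajectories follow these schemes.* Choose $\gamma>0$ with $\int_{\{f^0<\gamma M\}}\varphi_0\le h$. In a scheme from Step 1, call a particle extra if it is a birth, becomes an exit, or starts in $\{f^0<\gamma M\}$. Off a negligible set, there are at most $Ch^{1/3}\mu$ extra particles.

Let $\xi$ record the extra particles, and let $Z_0$ now denote the initial states of the others. The scheme is exactly copy 2 of Section 4.1, and its volume is $d\xi\,dZ_0$. Counting the marks gives
$$\int e^{c_0w(\xi)}d\xi\le e^{\sigma\mu},\qquad \sigma=C_Th^{1/3}|\log h|.$$

Compare Lemma 5 with (4.3). The lower bound on the volume survives the restriction $B_J\le o(1)$. Under this restriction, copy 1 is within $o(1)$ of $\varphi$ at every grid time.

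Integrating out $\xi$ loses at most $e^{\sigma\mu}$. On $Z_0$ we have $\log(f^0/M)=\max(\log(f^0/M),\log\gamma)$. The latter function is bounded and nonpositive. Applying Section 2.1 to the whole initial configuration of the scheme gives
$$\prod_{z\in Z_0}\frac{f^0}{M}(z)\ge\exp\Big(\mu\int\varphi_0\log\frac{f^0}M-o(\mu)\Big).$$
The probability therefore has rate at least $-\mathrm{Ent}(\varphi_0)-\mathcal J(\varphi,p)-o(1)$. Use Lemma 2 and let $h\to0$. ∎

## 5. A local description of the past

We now prove Proposition 4. Fix an ensemble and $\xi$. All estimates will be uniform in $\xi$.

Record each particle of a scheme by its last state, the index $i\le j$ of that state, and the index $i'\le i$ of its first state. By Liouville's theorem and (2.1), this identifies schemes with a set of marked configurations $\omega$ and preserves volume. The points with $i=j$ form $Z_j$, and the others form $\mathbf Y$.

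In Sections 5 and 6 we reverse time. The present is time $0$, the past is $[0,t_j]$, and the future is negative time.

### 5.1 Ghost lines

Points with $i'<i$ are *sources*. For now, assume that their speeds are at most $R$. Each source emits a *line* of generation $0$: its free flight from time $t_j-t_i$ to time $t_j$.

An *event* occurs when two lines begin to be within distance $\varepsilon$. It is either a *contact*, or an *overlap* at the start of one of the lines. Every contact between lines of generations less than $j$ creates two *children*, namely the scattered trajectories. Their generation is one more than the larger parental generation. The parents also continue. The initial proximity of a child to its parents and its sibling is not counted as an overlap.

A line $a$ is determined by a set $\mathrm{anc}(a)$ of at most $2^j$ sources. Adding sources never alters existing lines. Two lines are *adjacent* if they take part in a common event, as parents or children.

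A *test* is a tuple $\mathbf z=(z_1,\dots,z_l)$ at time $0$. Its *forest* consists of its free flights, called *roots*, and recursively of the children of contacts between forest lines and lines of $\omega$, up to depth $j$. We call the lines of $\omega$ *old*.

A set $P$ of sources is *attached* to $\mathbf z$ if every component of the graph formed by the lines of $P$ and the forest in $P$ contains a root.

**Lemma 6.** Among sets of a bounded number of sources, the connected ones have volume $O(\mu)$. Those attached to a given $\theta$-separated test have volume $O(1)$. Outside a part of volume $o(\mu)$, respectively $o(1)$ uniformly in the test, the following holds.

- Every event is a contact that merges two previously unconnected groups of lines. All roots count as one group.
- The volume is dominated by $C_*\mu$, respectively $C_*$, times Lebesgue measure in the source velocities and the contact times and normals.

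*Proof.* Follow the events in chronological order. When two groups merge, at least one has no root. Replace its position by the contact time and normal, with Jacobian $O(1/\mu)$. A merger by overlap costs $O(\varepsilon^d)$ instead. This proves the volume bounds and the domination.

Now consider the picture with $\varepsilon=0$ built from the mergers alone. By dominated convergence, it suffices to prove the following for almost all parameters: two lines of a group have distinct velocities, and they intersect only at a merger in which both take part.

We use induction. Let lines $a_1,a_2$ of groups 1 and 2 merge at time $\tau$, where group 2 has no root. Adding $u$ to all velocities of group 2 moves its lines by $(t-\tau)u$. For almost every $u$, no line of group 2 meets a line of group 1 at a time $t\ne\tau$, or has the same velocity.

The same holds for the children. Let $y$ be the relative velocity of $a_1$ and $a_2$. Relative to either parent, the children have velocities $\pm(y\cdot n)n$ and $\pm(y-(y\cdot n)n)$. Their mutual relative velocity is a reflection of $y$. All these have absolutely continuous laws.

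Finally, a coincidence of lines $b_1,b_2$ at time $\tau$ means $(x_{b_1}-x_{a_1})(\tau)=(x_{b_2}-x_{a_2})(\tau)$. This holds for only finitely many $\tau$, unless the two relative velocities agree. For $(b_1,b_2)\ne(a_1,a_2)$ that is a null condition, by induction and because velocities are linear in the source velocities.

Uniformity in the test follows from compactness. ∎

Let $\Gamma$ be the set of $\omega$ whose sources have speed at most $R$ and in which, on every line, the start and all events are at least $\delta$ apart. The set $\Gamma$ is stable under removing points. On $\Gamma$ the graph has bounded degree, and each source is an ancestor of boundedly many lines.

A violation of $\Gamma$ is witnessed by a fast source or by a connected set of at most $3\cdot2^j$ sources. By Lemma 6, the witnesses have volume at most $\gamma\mu$, with $\gamma$ arbitrarily small for suitable $R,\delta$. Remove a maximal disjoint family of witnesses and use (2.2). For any $\eta>0$, we can thus choose $R,\delta$ so that
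$$\text{off a negligible set, removing at most }\eta\mu\text{ sources puts }\omega\text{ in }\Gamma.\tag{5.1}$$

### 5.2 The weight

For $\omega\in\Gamma$, run the particles step by step, each during the lifetime given by its marks. If a contact involves a particle that has already collided in the current step, stop both particles. At the end of the step, also stop the collision partners of stopped particles, and all motions that are not allowed. Erase stopped particles from this step and later ones, by raising their index $i'$.

The result is a scheme $\bar\omega$ with the same $(\mathbf Y,Z_j)$. Schemes of the ensemble are unchanged by this procedure.

Influence passes between lines only at events or at the end of a step, and events on a line are $\delta$ apart. So *the fate of each line is determined by a graph neighborhood of bounded radius*.

Fix $U$. Let $\mathbf m$ be the vector consisting of the number of births divided by $\mu$ and finitely many quantities $\langle[Z_i]-g_i,q\rangle$, with $q$ bounded and Lipschitz. Choose these so that small $|\mathbf m|$ implies $U$. For a large constant $A'$, put $D(\mathbf m)=A'(\sqrt{1+|\mathbf m|^2}-1)$ and
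$$W(\omega)=\mathbf 1_{\text{constraint}}(\xi,\mathbf Y)\,\mathbf 1_\Gamma(\omega)\,e^{-\mu D(\mathbf m(\bar\omega))}.$$

Partition $\mathbb D$ into *cells*: dyadic cubes of side $r$ in $\{|v|_\infty\le1/r\}$, and the complement of that set. Say that $\omega$ is *capped* if $|Z_j\cap Q|\le2\mu\int_QM$ for every cell $Q$. Put
$$F=W\mathbf 1_{\text{capped}},\qquad\mathbb F[G]=\iint FG\,d\omega\,d\xi .$$

**Lemma 7.** Given $U,\eta,A$, we can choose $A',R,\delta$ so that, for every $r$ and every sufficiently small $U'$,
$$\mathbb F[G]\le e^{\eta\mu}\int_UG+e^{-A\mu},\qquad\int_{U'}G\le e^{\eta\mu}\,\mathbb F[G]+e^{-A\mu}.$$

*Proof.* For large $A'$, the region where $|\mathbf m(\bar\omega)|$ is not small contributes at most $e^{-A\mu}$. A scheme with $N$ births has at most $(j+1)^N$ preimages under $\omega\mapsto\bar\omega$. This proves the first inequality.

For the second, take a scheme in $U'$. It is capped, because $g_j\le M$. Give the sources selected in (5.1) the mark $i'=i$. Then, step by step, stop every particle whose collision partner is missing. The number of altered particles at most doubles at each step. The result is a scheme of the ensemble that lies in $\Gamma$, has the same $(\mathbf Y,Z_j)$, and has arbitrarily small $|\mathbf m|$. The same multiplicity bound applies. ∎

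For $W(\omega)>0$, define the insertion ratio, or Papangelou intensity,
$$\lambda(\mathbf z\mid\omega)=\sum_{\text{marks }i'}\frac{W(\omega\cup\mathbf z)}{W(\omega)},$$
where the inserted points have $i=j$. By locality, an insertion that stays in $\Gamma$ changes $\mu\mathbf m$ by a bounded vector $\mathbf d$. Each summand is therefore
$$\mathbf 1_\Gamma(\omega\cup\mathbf z)\,e^{-\nabla D\cdot\mathbf d}\,\big(1+O(1/\mu)\big).\tag{5.2}$$
In particular $\lambda\le\Lambda^l$, with $\Lambda$ independent of $r$ and $\varepsilon$. Both $\mathbf d$ and the indicator are determined by the neighborhood of the new lines of some fixed radius $n_0$.

## 6. Decoupling the future from the past

For $s\in[\theta,1]$, let $\mathsf B_u$ be the Galilean boost that moves positions at time $t$ by $(t+s)u$. It fixes positions at the future time $-s$.

A *wave with focal time $s$* is a measure $\nu=\phi\,d\mathbf z$, with $\phi\ge0$ supported on $\theta$-separated tests, such that
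$$\int\sup_u\phi(\mathsf B_u\mathbf z)\big|_{v_1=0}\,dx_1\,dz_2\cdots dz_l\le1.$$
Thus a wave is dominated by a mixture of Lebesgue measures on bounded pieces of boost orbits. Below, $\omega\in\Gamma$. Constants are uniform over waves, but the negligible sets may depend on the wave.

### 6.1 Forests of typical tests

**Lemma 8.** Let $\eta>0$.

(a) There is $\kappa>0$ such that the following holds off a negligible set. For every $E\subset\omega$ with $|E|\le\kappa\mu$, the tests whose forest meets an old line with an ancestor in $E$ have $\nu$-measure at most $\eta$.

(b) For each $n$ there is $\gamma>0$ with the following property. Consider a family of pairs $(\mathbf z,P)$, with $P$ attached to $\mathbf z$ and $|P|\le n$, whose $\nu\otimes\mathrm{vol}$ measure is at most $\gamma$. Off a negligible set, the tests that have such a $P\subset\omega$ have $\nu$-measure at most $\eta$.

*Proof.* (a) We induct on the depth $g$ of the forest line. Under $\mathsf B_u$, a line meets a fixed line for a set of $u$ of measure at most $C_*/\mu$. This settles $g=0$.

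Suppose that $\kappa'$ works for smaller depths with accuracy $\eta/2$. Enlarge $E$ to a set $\bar E$ of at most $C_*\kappa\mu$ sources that generates all lines with an ancestor in $E$. Suppose that a line of depth $g$ meets a line of $\bar E$ for tests of measure more than $\eta$.

Each such forest line is produced by a bounded set of sources. By induction, we can choose $N=\lfloor c_*\kappa'\mu\rfloor$ tests successively, each from a set of measure at least $\eta/2$, so that these sets of sources are disjoint and avoid $\bar E$.

For fixed $\bar E$, the pairs consisting of a test and such a set of sources have measure at most $C_*\kappa$. This follows from Lemma 6 by boosting the test and the sources together. By (2.1), the exceptional $\omega$ have volume at most $e^{C_*\mu}(C_*\kappa/\eta)^N$. Take $\kappa$ small.

(b) A set $P$ attached to a test lies within bounded distance of its forest. If the conclusion fails, (a) therefore lets us choose $N=\lfloor c_*\mu\rfloor$ tests with disjoint sets $P$, each from a set of measure at least $\eta/2$. The exceptional volume is at most $e^{C_*\mu}(2\gamma/\eta)^N$. ∎

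Call a test *tree-like* if all events of its forest are contacts with old lines, and the old lines in distinct contacts are more than $2n_0$ apart in the old graph. By Lemmas 6 and 8, off a negligible set the other tests have arbitrarily small $\nu$-measure as $\varepsilon\to0$. By (5.2) and locality, a tree-like test satisfies
$$\lambda(\mathbf z\mid\omega)=\prod_i\lambda(z_i\mid\omega)+O(1/\mu).\tag{6.1}$$

### 6.2 Forest lines are spread out

The *data* of a forest line at time $t$ consist of $s$, $t$, the velocity of its root, and the time, old velocity, normal and choice of child at each contact leading to it.

**Lemma 9.** There is an open set $\mathcal O$ of data, of full measure in the parametrization of Lemma 6 for each fixed test, with the following property. For compact $\mathcal K\subset\mathcal O$, small $\varepsilon$ and every $t$, the measure
$$\int\nu(d\mathbf z)\sum_{\text{forest lines with data in }\mathcal K}\delta_{x(t)}$$
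has density at most $C_*$.

*Proof.* Follow one boost orbit of tests, keeping the old lines fixed. For a forest line, put $\mathsf X(t)=D_ux(t)$ and $\mathsf N(t)=D_uv\,\mathsf X(t)^{-1}$. We define $\mathcal O$ inductively so that, on its compact subsets, two properties hold: $|\det\mathsf X|\ge c_*\mu^g$ at depth $g$, and $\mathsf N$ converges uniformly to a continuous function of the data. For a root, $\mathsf X=(t+s)\mathrm{Id}$.

At a contact with $a$, write $x(\tau)=x_a(\tau)+\varepsilon n$ and $y=v-v_a$. Then
$$\mathsf X(\tau)\,du+y\,d\tau=\varepsilon\,dn.$$
So the map $u\mapsto(\tau,n)$ has Jacobian $\mu|\det\mathsf X(\tau)|/|y\cdot n|$, and $dy=-\mathsf N(\tau)y\,d\tau+O(\varepsilon)$.

A child has velocity $v_a+P_ny$, where $P_n$ projects onto $n$ or onto $n^\perp$. Its position satisfies
$$dx'(t)=-P_n\big[y+(t-\tau)\mathsf N(\tau)y\big]d\tau+(t-\tau)\,\partial_n(P_ny)\,dn+O(\varepsilon).$$
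At $\varepsilon=0$, the determinant is $(t-\tau)^{d-1}$ times an affine function of $t$. At $t=\tau$, this affine function has modulus $|y\cdot n|^d$ or $|y-(y\cdot n)n|^2|y\cdot n|^{d-2}$. We exclude a null set of normals and at most one later time. This completes the induction.

For fixed old lines $a_1,\dots,a_g$ and fixed lattice lifts, the equation $x(t)=x$ is a polynomial system of bounded degree in $u$ and the contact times and normals. By Bézout's theorem it has boundedly many nondegenerate solutions. Each choice of old lines thus contributes density at most $C_*\mu^{-g}$. There are at most $(C_*\mu)^g$ choices. ∎

### 6.3 Equidistribution along waves

**Proposition 10.** Suppose that the ensemble is transparent. Given $\eta>0$, there is $L_0$ with the following property. For each $\omega$ and $s$ there is an $L_0$-Lipschitz function $\bar\lambda(\mathbf z)$ such that, for every wave $\nu$ with focal time $s$ and every fixed finite family of functions $|\chi|\le1$,
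$$\Big|\int(\lambda-\bar\lambda)\,\chi\,d\nu\Big|\le\eta$$
off a negligible set.

*Proof.* We show that the forest behaves like a branching process with a mollified collision rate.

*Step 1: $\lambda$ is a continuous function of the forest.* Call a tree-like test *regular* if two conditions hold:

- Its root speeds are at least $\delta'$ away from $R$.
- Each contact time is at least $\delta'$ away from the grid times, the other contact times, and the times in the $n_0$-neighborhood of the old line involved. The same holds for all these times shifted by $\pm\delta$.

By Lemmas 6 and 8, the irregular tests have small measure when $\delta'$ is small. A regular forest has at most $N_0=\lceil T/\delta'\rceil$ contacts.

Give each old line a *type* from a finite list. The type records the genealogy, marks and order of events and grid times in its $n_0$-neighborhood. It also records the positions, velocities and times there, to a small fixed precision.

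Describe a contact by $e=(i,t,v_a,n,\text{type}(a))$, where $i$ indexes the forest line. A *state* is a list $\mathsf x=(\mathbf z,e_1,\dots,e_m)$. It determines the forest lines up to $O(\varepsilon)$. Let $x_i(t),v_i$ denote their values at $\varepsilon=0$.

Since the ensemble is transparent, the procedure of Section 5.2 runs identically for regular tests with nearby states. By (5.2) and Lipschitz extension, $\lambda$ is close on regular tests to $V(\mathsf x)$ for some $0\le V\le\Lambda^l$, whose Lipschitz constant is bounded independently of $\omega$ and $\varepsilon$.

Choose a Lipschitz cutoff $0\le\zeta(\mathsf x,i,t)\le1$, compactly supported in $\mathcal O$. By Lemmas 6 and 8, we can arrange that $\zeta=1$ at all contacts, except for tests of measure much smaller than $\eta/(N_0\Lambda^l)$.

*Step 2: thinning and value functions.* Let $\omega'$ retain each source independently with probability $1-\kappa_0$. Lines keep their types. Let $\mathsf E$ denote expectation over this thinning, and put $q_a=(1-\kappa_0)^{|\mathrm{anc}(a)|}$. For small $\kappa_0$, a regular forest is unchanged with probability close to one.

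Put $V_{N_0}(\mathsf x,t)=V(\mathsf x)$. For $m<N_0$, take a spatial mollifier $\rho_m$ and solve, for states of length $m$,
$$\partial_tV_m+\sum_aq_a\mathcal M_a=0,\qquad V_m(\mathsf x,t_j)=V(\mathsf x).$$
Here $a$ runs over the old lines present at time $t$, and
$$\mathcal M_a=\frac1\mu\sum_i\rho_m\big(x_i(t)-x_a(t)\big)\int((v_a-v_i)\cdot n)_+\,\Phi(\mathsf x,e)\,dn,$$
$$\Phi(\mathsf x,e)=\zeta(\mathsf x,i,t)\,\big[V_{m+1}((\mathsf x,e),t)-V_m(\mathsf x,t)\big].$$
The maximum principle gives $0\le V_m\le\Lambda^l$. The Lipschitz constant of $V_m$ depends on $\rho_m,\rho_{m+1},\dots$, but not on the earlier mollifiers. We choose the mollifiers in decreasing order of $m$, and put $\bar\lambda(\mathbf z)=V_0(\mathbf z,0)$.

Let $\tau_m$ and $\mathsf x_m$ be the successive contact times and states of the forest in $\omega'$. Put $\tau_0=0$, and let the last interval end at $t_j$. If $\zeta=1$ at the contacts, then $V(\text{last state})-\bar\lambda$ is the sum over $m<N_0$ of the bounded quantities
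$$\Phi(\mathsf x_m,e_{m+1})-\int_{\tau_m}^{\tau_{m+1}}\sum_aq_a\mathcal M_a\,dt.\tag{6.2}$$
The first term is absent if there is no further contact, and states are stopped at length $N_0$. It remains to show that the mean of (6.2) against $\chi\,d\nu$ and $\mathsf E$ is arbitrarily small.

For a line $a$ with no ancestor in $\omega'$, put
$$\mathcal E_a(\omega')=\int\chi\Big[\sum_{e}\Phi(\mathsf x_m,e)-\int_{\tau_m}^{\tau_{m+1}}\mathcal M_a\,dt\Big]d\nu,$$
where $e$ runs over the contacts of the forest with $a$ during $(\tau_m,\tau_{m+1})$. Up to an arbitrarily small error, the mean of (6.2) equals
$$\sum_aq_a\,\mathsf E\,\mathcal E_a\big(\omega'\setminus\mathrm{anc}(a)\big)=\sum_aq_a\,\kappa_0^{-|\mathrm{anc}(a)|}\,\mathsf E\big[\mathbf 1_{\mathrm{anc}(a)\cap\omega'=\varnothing}\,\mathcal E_a(\omega')\big].\tag{6.3}$$

Indeed, for tree-like tests the contact terms agree exactly. For any test, a line $a$ of $\omega'$ that contributes after removing $\mathrm{anc}(a)$ must share an ancestor with one of the first $m+1$ lines contacted. There are at most $C_*$ such lines, so the other tests contribute little. In the mollified terms, removing $\mathrm{anc}(a)$ affects tests of arbitrarily small measure, by Lemma 8(a).

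*Step 3: the replacement.* By (6.3), it suffices to prove the following. Given $\eta'>0$, for sufficiently narrow $\rho_m$ and off a negligible set, every splitting $\omega=\omega'\sqcup\omega''$ satisfies
$$\sum_{a\text{ line of }\omega''}|\mathcal E_a(\omega')|\le\eta'.\tag{6.4}$$

Fix $\omega'$ and $\chi$. Also fix the types of the lines of $\omega'$, at a cost of $e^{C_*\mu}$ choices. Replace $V_m,V_{m+1}$ by members of a finite net.

By Lemma 9, the measure
$$\int\nu(d\mathbf z)\,\chi\,\mathbf 1_{\tau_m<t<\tau_{m+1}}\sum_i((v-v_i)\cdot n)_+\,\Phi\;\delta_{\text{position of line }i\text{ at time }t}$$
has a density $\Psi(t,x,v,n,\text{type})$. This density is bounded and Lipschitz in $v$, with constants *independent of $\rho_m$*. For almost every line $a$, collision coordinates give
$$\mu\,\mathcal E_a=\iint\big[\Psi(t,x_a(t)+\varepsilon n,v_a,n)-(\rho_m*\Psi)(t,x_a(t),v_a,n)\big]dt\,dn+o(1),$$
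where $t$ runs over the lifetime of $a$.

For every $a$ we also have $\mu|\mathcal E_a|\le C_*$. This follows from Lemma 9 with a slightly larger compact set, since a contact keeps two lines within distance $C_*\varepsilon$ for a time $\varepsilon$.

Apply Lemma 3(a), using a finite grid of starting times. It shows that $\mu|\mathcal E_a|$ is as small as we wish unless $a$ belongs to an exceptional set of lines. The measure $\gamma$ of that set tends to zero with the width of $\rho_m$, and the set does not depend on $\omega''$.

If (6.4) fails, then $\omega''$ has at least $c_*\eta'\mu$ exceptional lines. By bounded degree, a fixed fraction of them have disjoint ancestors. By Lemma 6 and Galilean invariance, the ancestor sets of exceptional lines have volume at most $C_*\gamma\mu$. For small $\gamma$, the bound (2.2) beats the $e^{C_*\mu}$ choices. Identity (2.1) accounts for all splittings. ∎

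### 6.4 The decoupling inequality

Let $\Pi$ be conditional expectation on products of cells, with respect to $M^{\otimes l}d\mathbf z$. Below, $\sum_{\mathbf z}$ runs over $l$-tuples of distinct points of $Z_j$.

**Lemma 11.** Fix $l,\theta,\eta$. Suppose that either

1. the ensemble is transparent and $\phi M^{\otimes l}d\mathbf z$ is a wave, or
2. $\phi=\mu\psi\mathbf 1_{z_1\sim z_2}$, with $\psi$ in a fixed compact family as in Lemma 3(b), or $\phi=\mu^2\mathbf 1_{z_1\sim z_2}\mathbf 1_{z_2\sim z_3}$.

If $r$ is small, and then $\varepsilon$ is small, every bounded $H\ge0$ satisfies
$$\Big|\mathbb F\Big[\sum_{\mathbf z}(\phi-\Pi\phi)(\mathbf z)\,H(\omega\setminus\mathbf z)\Big]\Big|\le\mu^l\big(\eta\,\mathbb F[H]+e^{-A\mu}\sup H\big).$$
For arbitrary $\phi$, the left side is at most $2(\Lambda\mu)^l\,\mathbb F[H]\int|\phi|M^{\otimes l}$.

*Proof.* The set $\Gamma$ and the cap are stable under removal. So by (2.1), the left side equals $\mu^l|\mathbb F[H\mathcal I]|$, where
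$$\mathcal I=\int\lambda\,\chi\,(\phi-\Pi\phi)\,M^{\otimes l}d\mathbf z .$$
Here $\chi$ is the indicator that the insertion respects the cap. It is constant on products of cells. The last assertion follows at once.

In case 1, $(\Pi\phi)M^{\otimes l}$ is bounded by a multiple of an average of small translates of $\phi M^{\otimes l}$. It is therefore a bounded multiple of a wave with the same focal time and parameter $\theta/2$. Proposition 10 replaces $\lambda$ by $\bar\lambda$ in both terms. What remains is $\int(\bar\lambda-\Pi\bar\lambda)\chi\phi M^{\otimes l}=O(L_0r)$.

In case 2, both measures are dominated by multiples of waves, apart from a small mass of non-separated tuples, estimated as in Lemma 1. By (6.1), we may replace $\lambda\chi$ by $g^{\otimes l}$, where $g=\lambda\chi$ is the bounded one-particle function. What remains is
$$\int\big(g^{\otimes l}-(\Pi g)^{\otimes l}\big)\phi\,M^{\otimes l}.$$
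By Lemma 3(b), $\mathcal R_\varepsilon g$, $\mathcal R_\varepsilon\Pi g$ and $\Pi\mathcal R_\varepsilon\Pi g$ are uniformly close in $L^q(M)$. So this integral is small. ∎

## 7. Proof of Proposition 4

By Lemma 7, it suffices to prove the estimates for $\mu^{-1}\log\mathbb F$, with an arbitrarily small error $\eta$. Parameters are chosen in the order
$$A,\eta;\qquad U,A';\qquad R,\delta;\qquad s_0,\theta;\qquad r;\qquad U';\qquad\varepsilon.$$
On capped configurations, all functions $H$ below are at most $e^{C_*\mu}$. We use Lemma 11 only polynomially many times, so we omit its additive errors.

If $\phi\ge0$ and $H(\omega\setminus\mathbf z)\le C^lH(\omega)$, the cap gives
$$\mathbb F\Big[\sum_{\mathbf z}\Pi\phi(\mathbf z)\,H(\omega\setminus\mathbf z)\Big]\le(C\mu)^l\,\mathbb F[H]\int\phi\,M^{\otimes l}.\tag{7.1}$$
The constant here does not involve $\Lambda$. This is why the constants in Proposition 4 do not depend on the past.

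**Proof of (P).** Let $H=e^{\alpha X}$ and $y(\alpha)=\mathbb F[H]$, for $0\le\alpha\le1$. Adding or removing a particle changes $H$ by a factor at most $C$.

Let $N_3$ count the paths $z_1\sim z_2\sim z_3$ in $Z_j$. Lemma 11 and (7.1) give $\mathbb F[N_3H]\le Ch^2\mu y$.

Components with at least three points contribute $O(N_3)$ to $X$. An isolated pair $\mathbf z$ satisfies $H(\omega)=e^{\alpha\psi_p}H(\omega\setminus\mathbf z)$. Put $\phi=\frac12\psi_pe^{\alpha\psi_p}\mathbf 1_{z_1\sim z_2}$. Then
$$y'=\mathbb F\Big[\sum_{\mathbf z}\phi\,H(\omega\setminus\mathbf z)\Big]+O(h^2\mu y)=\mathbb F\Big[\sum_{\mathbf z}\Pi\phi\,H(\omega\setminus\mathbf z)\Big]+O(h^2\mu y).$$

We have $H(\omega\setminus\mathbf z)=H(\omega)$ when both points are isolated. By the cap, $\sum_{z_2}|\Pi\phi(z_1,z_2)|\le Ch(1+|v_1|)$. Replacing $H(\omega\setminus\mathbf z)$ by $H(\omega)$ therefore costs at most
$$Ch\,\mathbb F\Big[H\sum_{z_1\sim z_3}(1+|v_1|)\Big]\le Ch^2\mu y,$$
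again by Lemma 11 and (7.1).

The cell-averaged density of $[Z_j]$ is at most $2M$. By the proof of Lemma 7, it is weakly close to $g_j$, apart from a contribution $e^{-A\mu}$. Lemma 3(b) then gives
$$\sum_{\mathbf z}\Pi\phi=\mu\,\partial_\alpha\mathcal H_h(g_j,\alpha p)+O(\eta\mu).$$
Integrating the resulting differential inequality for $y$ proves (P).

**Proof of (A).** Define $\mathcal N_t$ like $\mathcal N$, using sets closed by time $t$. Then $\mathcal N_0\le1$. Divide $[0,s]$ into intervals of length $\varsigma\approx\mu^{-2}$.

Suppose that a set is closed by time $t+\varsigma$ but not by time $t$. Remove the group $\mathbf z$ that is infected last. The remainder $Y$ is closed, and its motion up to that instant does not depend on $\mathbf z$. Up to null sets, there are two cases.

*Case 1: $\mathbf z$ is a cluster of size $l\le k$ that hits a particle of $\mathcal B^c\cup Y$.* During the interval, the spheres of radius $\varepsilon$ around those particles sweep a set covered by at most
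$$Cb\mu(\varepsilon/\varsigma)^{d-1}=Cb\,\varsigma^{1-d}$$
cubes of a fixed grid of mesh $\varsigma$. This uses only the total length of the paths, which is at most $Cb\mu\varsigma$.

For a cube $Q$, let $H_Q$ be $e^X$ times the part of $\mathcal N_{t+\varsigma}$ coming from the sets $Y$ whose cover includes $Q$. Thus
$$\sum_QH_Q\le Cb\,\varsigma^{1-d}e^X\mathcal N_{t+\varsigma}.$$
Let $\phi_Q$ be $e^{c_0w}/l!$ on the clusters completed by time $t+\varsigma$ that have a particle within $C\varsigma w$ of $Q$ at time $t$, and zero elsewhere. Lemma 1 and translation invariance give
$$\mu^l\int\phi_Q\,M^{\otimes l}\le\mu\,\varsigma^d\,C^ls^{l-1}.$$

Let $t\ge s_0$. Boosts with focal time $t$ preserve clusters and their positions at time $t$. So the $\theta$-separated part of $\phi_QM^{\otimes l}$ is at most $C_*\mu^{1-l}\varsigma^d$ times a wave. By Lemma 1, the remainder has arbitrarily small relative mass. Apply Lemma 11 and (7.1), and sum over $Q$ and $l$. For $Cs_*\le1/2$, this case contributes at most
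$$(Cb+\eta)\,\mu\varsigma\;\mathbb F[e^X\mathcal N_{t+\varsigma}].$$

*Case 2: $\mathbf z$ is a heavy cluster of size at most $2k$, completed in $(t,t+\varsigma]$.* Use Lemma 1 with $|I|=\varsigma$. Clusters that are heavy because $w>k/s$ gain a factor $e^{-c_0k/s}\le(Cs)^k$. The same argument bounds this contribution by
$$\big(C(Cs)^k/s+\eta\big)\,\mu\varsigma\;\mathbb F[e^X\mathcal N_{t+\varsigma}].$$

For $t<s_0$, use the last assertion of Lemma 11 instead. The resulting coefficients sum to at most $C_*s_0\mu\le\eta\mu$ when $s_0$ is small.

We have bounded each increment of $\mathbb F[e^X\mathcal N_t]$. Since $\mu\varsigma\to0$, the discrete Gronwall lemma gives (A).

**Proof of (D).** The function $G_q$ is increasing in $Z_j$, and adding a point changes it by at most $1$. It is bounded by $\sum_{l\le k}\sum_{\mathbf z}\phi_l(\mathbf z)$, where $\phi_l=\frac1{l!}\sum_iq(z_i(s))$ on clusters completed by time $s$, and zero elsewhere.

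Change variables to the states at time $s$. Time reversal, translation invariance and Lemma 1 give
$$\mu^l\int\phi_l\,M^{\otimes l}\le\mu\,C^ls^{l-1}\int q\,e^{-\beta|v|^2/2}\,dz.$$
Apply Lemma 11 and (7.1) as above, with $H=e^{\alpha G_q}$. This yields
$$\partial_\alpha\mathbb F[H]\le\mu\Big(C\int q\,e^{-\beta|v|^2/2}\,dz+\eta\Big)\mathbb F[H].$$
Integrating over $0\le\alpha\le1$ proves (D). This completes the proof of Proposition 4, and hence of Theorems 1 and 2. ∎
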